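# Exact Lagrangians and autoequivalences of all tree plumbings of T\*S²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_\Gamma$ be the plumbing of copies of $T^*S^2$ along any finite tree. We prove that every Lagrangian sphere in $X_\Gamma$ is Fukaya-isomorphic to the image of a core sphere under Dehn twists in the cores. We also prove that every closed connected exact graded Lagrangian represents a root of the Kac–Moody algebra of $\Gamma$. These results follow from a classification of the spherical objects and finite-length hearts in the 2-Calabi–Yau category of an arbitrary graph, over any field and without assuming formality. We deduce the structure of its autoequivalence group, and the connectedness of the stability space of every Kleinian resolution.

## 1. Results

Let $\Gamma$ be a finite connected graph without loops, with vertex set $I$ and $a_{ij}$ edges between $i$ and $j$. Give $\mathbb R^I$ the form $(\alpha_i,\alpha_j)=2\delta_{ij}-a_{ij}$, with Weyl group $W$. The Artin group $G$ has generators $s_i$, which commute if $a_{ij}=0$ and satisfy the braid relation if $a_{ij}=1$.

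For a tree $\Gamma$, Etgü and Lekili [EL] computed a dg algebra $\mathscr B_\Gamma$ modelling the wrapped Fukaya category of $X_\Gamma$, and proved Koszul duality in types $A$ and $D$. We use their model to study the Lagrangians themselves, for every tree.

**Theorem 1.** *Let $\Gamma$ be a tree, and work over any field. Let $L\subset X_\Gamma$ be a closed connected exact graded spin Lagrangian. Let $\tau_i$ be the Dehn twists in the core spheres.*

1. *For some $\tau\in\langle\tau_i\rangle$, the Floer cohomologies of $\tau L$ with all the cocores lie in one common degree. The class $[L]\in H_2(X_\Gamma)=\mathbb Z^I$ is a root of the Kac–Moody algebra of $\Gamma$. In particular it is nonzero.*
2. *If $L$ is a sphere, it is isomorphic in the Fukaya category to the image of a core sphere under an element of $\langle\tau_i\rangle$.*
3. *If $\Gamma$ is not Dynkin, there is a homomorphism $\pi_0\mathrm{Symp}_c(X_\Gamma)\to G\rtimes\mathrm{Aut}\,\Gamma$ with $\tau_i\mapsto s_i^{-1}$. So the $\tau_i$ generate a copy of $G$, which is a retract of a subgroup of finite index.*

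The underlying results are algebraic. Let $\mathcal D$ be the homotopy category of a pretriangulated dg category over a field $\Bbbk$, with each $\mathrm{Hom}^*(E,F)$ finite-dimensional. We call $\mathcal D$ a **$\Gamma$-category** if it has a bounded t-structure with heart $\mathcal A$, objects $S_i\in\mathcal A$, and a homomorphism $[\,\cdot\,]:K_0(\mathcal D)\to\mathbb Z^I$ such that:

- $\dim\mathrm{Hom}^k(E,F)=\dim\mathrm{Hom}^{2-k}(F,E)$;
- $\chi(E,F)=([E],[F])$;
- $[M]\in\mathbb N^I\setminus\{0\}$ for every nonzero $M\in\mathcal A$;
- $[S_i]=\alpha_i$ and $\mathrm{End}(S_i)=\Bbbk$.

Then $\mathcal A$ has finite length, and for $M,N\in\mathcal A$
$$([M],[N])=\dim\mathrm{Hom}(M,N)+\dim\mathrm{Hom}(N,M)-\dim\mathrm{Hom}^1(M,N).\tag{1}$$
So the $S_i$ are simple and spherical. By [ST], $G$ acts on isomorphism classes of objects and on hearts, with $s_i$ acting as the inverse twist $T_{S_i}^{-1}$. It acts on classes through $W$.

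Let $\mathcal D_0$ be the triangulated subcategory generated by the $S_i$, and put $\mathcal A_0=\mathcal A\cap\mathcal D_0$. For non-Dynkin $\Gamma$, the *standard* example is the derived category of nilpotent modules over the complex preprojective algebra.

Two objects are **orthogonal** if $\mathrm{Hom}^*$ between them vanishes. A nonzero object $E$ is **admissible** if $\mathrm{Hom}^{<0}(E,E)=0$, the algebra $\mathrm{End}(E)$ is semisimple, and $E$ is not a sum of two nonzero orthogonal objects.

**Theorem 2.** *In any $\Gamma$-category:*

1. *Every admissible object lies in $g\mathcal A[n]$ for some $g\in G$ and $n\in\mathbb Z$.*
2. *Suppose $\mathrm{Hom}^{<0}(E,E)=0$ and $\mathrm{End}(E)$ is a division algebra. Then either $E\cong gS_i$, or $E\cong gM[n]$ with $M\in\mathcal A$ and $([M],\alpha_i)\le0$ for all $i$. In particular, every spherical object is some $gS_i$.*
3. *Every finite-length bounded heart of $\mathcal D_0$ is some $g\mathcal A_0[n]$.*

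**Theorem 3.** *Suppose $\Gamma$ is not Dynkin. Then $\mathbb Z\times G$ acts simply transitively on the finite-length bounded hearts of $\mathcal D_0$. There is a homomorphism*
$$\mathrm{Aut}(\mathcal D_0)\to\mathbb Z\times(G\rtimes\mathrm{Aut}\,\Gamma)$$
*which is the identity on $\mathbb Z\times G$. Its kernel consists of the autoequivalences fixing every $S_i$ up to isomorphism.*

**Corollary 4.** *Let $\mathrm{Stab}$ be the space of stability conditions on $\mathcal D_0$ with the support property.*

1. *All stability conditions with finite-length heart lie in one component $\mathrm{Stab}^\circ$, and every autoequivalence preserves it.*
2. *If $\Gamma$ is affine, then $\mathrm{Stab}$ is connected. For the standard category, which is that of a Kleinian resolution [Br], it is contractible.*

### Earlier work and what is new

Spherical objects were classified in finite and affine type $A$ by Ishii–Uehara [IU], and in type $ADE$ by Bapat–Deopurkar–Licata [BDL] and Hara–Wemyss [HW]. The last paper also classifies hearts. Connectedness of $\mathrm{Stab}$ was known in these types [IUU, BDL, HW]. For Lagrangians and symplectic mapping classes in type $A$, see [AS, Wu, KSW]. Ikeda [Ik, §1.2] predicted the autoequivalence group for arbitrary graphs.

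The main new result is Theorem 2, which includes affine types $D$ and $E$ and all indefinite types. To my knowledge the following consequences are also new:

- parts (1) and (2) of Theorem 1, and the retraction in part (3);
- the description of all autoequivalences in Theorem 3;
- the invariance and connectedness statements in Corollary 4.

Section 5 also proves that $G$ acts faithfully and satisfies the $K(\pi,1)$ conjecture. Earlier cases include [ST, BT, IUU] for faithfulness and [PS] for the conjecture. I recall a 2026 OpenAI manuscript [OA] announcing the $K(\pi,1)$ conjecture for all Artin groups by means of "harmonic heights". I have not been able to consult it and use no result from it. I credit to it the idea of measuring spherical cosets by harmonic extension, and I claim no priority for the $K(\pi,1)$ statement or for faithfulness of the standard action. The use of extreme cohomology objects follows [IU, BDL, HW].

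I do not prove a classification up to Hamiltonian isotopy, or connectedness of all of $\mathrm{Stab}$ in indefinite type.

## 2. Tilting

We index homologically. Thus $H_kE=H^{-k}_{\mathcal A}(E)$, and $\mathcal D_{[m,n]}$ consists of the objects with $H_k=0$ outside $[m,n]$. A superscript indicates another heart. All hearts are bounded.

For $E\in\mathcal D_{\le0}$ and $F\in\mathcal D_{\ge0}$, composition with $F\to H_0F$ and $H_0E\to E$ gives
$$\mathrm{Hom}(H_0F,H_0E)\cong\mathrm{Hom}(F,E),\qquad \mathrm{Hom}^1(H_0F,H_0E)\hookrightarrow\mathrm{Hom}^1(F,E).\tag{2}$$
This follows from the truncation triangles.

Write $\mathcal B'\le\mathcal B$ if $\mathcal D^{\mathcal B'}_{\ge0}\subset\mathcal D^{\mathcal B}_{\ge0}$. The hearts with $\mathcal B[1]\le\mathcal B'\le\mathcal B$ are the tilts $\langle\mathcal F[1],\mathcal T\rangle$ at torsion pairs $(\mathcal T,\mathcal F)$ of $\mathcal B$. Here $\mathcal F=\mathcal B\cap\mathcal B'[-1]$, and we call $\mathcal B'$ the tilt at $\mathcal F$. We use the following standard facts.

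- **(T1)** If $E\in\mathcal D^{\mathcal B}_{\le n}$, then $E\in\mathcal D^{\mathcal B'}_{\le n}$ and $H_n^{\mathcal B'}E$ is the torsion part of $H^{\mathcal B}_nE$.
- **(T2)** An object $E\in\mathcal D^{\mathcal B}_{\ge m}$ lies in $\mathcal D^{\mathcal B'}_{\ge m}$ if and only if $\mathrm{Hom}(H_m^{\mathcal B}E,\mathcal F)=0$.
- **(T3)** An object $E\in\mathcal D^{\mathcal B'}_{\le n}$ lies in $\mathcal D^{\mathcal B}_{\le n}$ if and only if $\mathrm{Hom}(\mathcal F[1],H_n^{\mathcal B'}E)=0$.
- **(T4)** A heart $\mathcal B''\le\mathcal B$ satisfies $\mathcal B''\le\mathcal B'$ if and only if $\mathcal F\subset\mathcal D^{\mathcal B''}_{\le-1}$.

Call $J\subset I$ **spherical** if it spans a disjoint union of Dynkin diagrams. Let $W_J$ and $G_J$ be the corresponding subgroups. We identify each $w\in W_J$ with its positive reduced lift in $G_J$, and write $\Delta_J$ for the longest element.

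Let $\mathcal N_J\subset\mathcal A$ consist of the objects whose class is supported on $J$. By (1), a simple object $M\not\cong S_j$ has $([M],\alpha_j)\le0$. The form is positive definite on $\mathbb R^J$, so the simple objects of $\mathcal N_J$ are exactly the $S_j$ with $j\in J$. Let $\mathcal D_J$ be the triangulated subcategory they generate. It is $G_J$-stable and has heart $\mathcal N_J$.

The next lemma is known for preprojective algebras [Mi]. We prove it from our axioms.

**Lemma 5.** *The hearts $w\mathcal A$ with $w\in W_J$ are exactly the tilts of $\mathcal A$ at torsion-free classes $\mathcal F_w\subset\mathcal N_J$. Moreover $\mathcal F_{\Delta_J}=\mathcal N_J$.*

*Proof.* We have $s_jS_j=S_j[1]$. For any other simple $M$, the object $s_jM$ is an extension of $M$ by copies of $S_j$, and $\mathrm{Hom}(s_jM,S_j)=\mathrm{Hom}(M,S_j[-1])=0$. So $s_j\mathcal A$ is contained in the tilt at $\mathrm{add}\,S_j$. Nested hearts are equal, so it is that tilt.

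Let $\mathcal A'$ be the tilt at $\mathcal N_J$. We must show that the $w\mathcal A$ are exactly the hearts between $\mathcal A'$ and $\mathcal A$.

Suppose $\mathcal A'\le w\mathcal A\le\mathcal A$ and $\ell(ws_j)>\ell(w)$. The simple object $wS_j$ of $w\mathcal A$ lies in $\mathcal N_J$ or $\mathcal N_J[1]$. Its class $w\alpha_j$ is positive, so it lies in $\mathcal N_J$. Then (T4) gives $\mathcal A'\le ws_j\mathcal A$. By induction every $w\mathcal A$ lies in the interval.

Conversely, suppose $\mathcal A'\le\mathcal B<w\mathcal A$. Then $\mathcal B$ is the tilt of $w\mathcal A$ at a nonzero class contained in $\mathcal D_{\ge0}\cap\mathcal D^{\mathcal A'}_{\le-1}=\mathcal N_J$. This class contains a simple object $wS_j$ with $j\in J$. Hence $\ell(ws_j)>\ell(w)$, and $\mathcal B\le ws_j\mathcal A$ by (T4). As $W_J$ is finite, this process reaches $\mathcal B$.

Finally, if $w\mathcal A=\mathcal A'$, then $w\alpha_j<0$ for all $j\in J$. So $w=\Delta_J$. ∎

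We call a subset $bW_J\subset bG_J$ an **apartment**.

**Lemma 6.** *Let $E\in\mathcal D_{[l,n]}$ with $l<n$ and $\mathrm{Hom}(H_lE,H_nE)=0$. Then there is an apartment $bW_J$ containing $1$ such that $E\in g\mathcal D_{[l,n]}$ for all $g\in bW_J$. If $H_nE\in\mathcal N_J$, then also $E\in b\Delta_J\mathcal D_{[l,n-1]}$.*

*Proof.* Put
$$\mathcal F=\{Z\in\mathcal N_J:\mathrm{Hom}(H_lE,Z)=0\},\qquad \mathcal T=\{Z\in\mathcal N_J:\mathrm{Hom}(Z,\mathcal F)=0\}.$$
Write $\mathcal F=\mathcal F_w$ and $\Delta_J=w'w$ with $w'\in W_J$. Let $b$ be the inverse of $w'$ in $G_J$. Then $b\Delta_J=w$, so $E\in b\Delta_J\mathcal D_{\ge l}$ by (T2).

Since $b\mathcal N_J[1]=w\mathcal N_J$, the heart $\mathcal A=bw'\mathcal A$ is the tilt of $b\mathcal A$ at $b\mathcal N_J\cap\mathcal N_J[-1]=\mathcal T[-1]$. Every subobject of $H_nE$ in $\mathcal N_J$ belongs to $\mathcal F$, so $\mathrm{Hom}(\mathcal T,H_nE)=0$. Thus $E\in b\mathcal D_{\le n}$ by (T3).

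All hearts of the apartment lie between $b\Delta_J\mathcal A$ and $b\mathcal A$, which proves the first claim. If $H_nE\in\mathcal N_J$, then $H_nE\in\mathcal F$, and (T1) gives the second. ∎

## 3. Heights

Let $\mathcal P$ be the poset of cosets $gG_J$ with $J$ spherical, ordered by inclusion. Fix $E$ with $\mathrm{Hom}^{<0}(E,E)=0$, and integers $m\le n$. Call $g$ **allowed** if $E\in g\mathcal D_{[m,n]}$. Call a coset allowed if it contains an allowed element. The allowed cosets form a subposet $\mathcal P[m,n]$.

For the rest of this section let $m<n$. Put
$$X_g=H_n(g^{-1}E),\qquad d(g)=[X_g]\in\mathbb N^I.$$
Replacing $E$ by $g^{-1}E$ translates all these notions, so we may move any chosen $g$ to $1$.

A twist in $S_i$ changes an object by a cone on shifts of $S_i$. By the long exact cohomology sequence, $d_j$ is therefore constant on $C=gG_J$ for $j\notin J$. Define $u=u(C)\in\mathbb R^I$ by
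$$u_j=d_j(g)\quad(j\notin J),\qquad (u,\alpha_j)=0\quad(j\in J).$$
The inverse Cartan matrix of $J$ has nonnegative entries, so $u\ge0$. Set
$$h(C)=\sum_j u_j,\qquad r_j(C)=(u,\alpha_j).$$
The values of $h$ are nonnegative rationals with bounded denominators. By (2) and Lemma 6, an allowed coset has $h=0$ exactly when it belongs to $\mathcal P[m,n-1]$.

The **vertices** of $C$ are the cosets $v=gG_{J\setminus i}$ with $g\in C$ and $i\in J$. Put
$$x_C(v)=d_i(g)-u_i(C).$$

**Lemma 7.** *(a) For $C'=gG_{J'}\subset C=gG_J$ there are positive constants $c_j,c'_j$ with*
$$h(C')-h(C)=\sum_{j\in J\setminus J'}c_j\,r_j(C')=\sum_{j\in J\setminus J'}c_j'\,x_C(gG_{J\setminus j}).$$

*(b) If $K$ is spherical, $r_k(C)\ge0$ for all $k\in K$, and $r_j(C)>0$, then $K\cup\{j\}$ is spherical.*

*Proof.* (a) The vector $z=u(C')-u(C)$ is supported on $J$, and $(z,\alpha_j)=r_j(C')$ for $j\in J$. Inverting the Cartan matrix of $J$ gives the first formula. The coordinates of $z$ on $J\setminus J'$ are the numbers $x_C(gG_{J\setminus j})$. Its coordinates on $J'$ are nonnegative combinations of these, since $(z,\alpha_j)=0$ for $j\in J'$. This gives the second formula.

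(b) Restrict $u(C)$ to the component of $K\cup\{j\}$ containing $j$. We get a nonnegative vector whose image under that component's Cartan matrix is nonnegative and nonzero. This forces finite type [Kac, Theorem 4.3]. ∎

For an allowed $b\in C$, define the polytope
$$\Pi_b=\mathrm{conv}\{[X']:X'\subset X_b,\ X_b/X'\in\mathcal N_J\}\subset u(C)+\mathbb R^J.$$
The vertices $bwG_{J\setminus i}$ of the apartment $bW_J$ are indexed by the vertices of the Coxeter complex of $W_J$.

**Lemma 8.** *(a) If $x_C\ge0$ at all vertices of $bW_J$, then $u(C)\in\Pi_b$. If $x_C>0$ at all of them, then $u(C)$ is an interior point of $\Pi_b$ in $u(C)+\mathbb R^J$.*

*(b) The vertices with $x_C<0$ span a connected or empty subcomplex of the Coxeter complex.*

*(c) Suppose $Y\in\mathcal A$ satisfies $\mathrm{Hom}(Y,\mathcal N_J)=0$ and $\mathrm{Hom}(Y,X_b)=\mathrm{Hom}^1(Y,X_b)=0$. Then*
$$([Y],[X'])=\dim\mathrm{Hom}(X',Y)$$
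*for every $X'$ in the definition of $\Pi_b$. In particular $([Y],\cdot)\ge0$ on $\Pi_b$.*

*Proof.* Take $b=1$ and $X=X_1$. Let $\omega_i$ be the $i$-th coordinate functional, and let $t_wX$ be the torsion part of $X$ for the tilt $w\mathcal A$.

The functional $w\omega_i$ is nonnegative on $w\mathcal A$. So it is nonnegative on torsion objects and nonpositive on $\mathcal F_w$. For $X'\subset X$, the object $t_wX/(X'\cap t_wX)$ is torsion and $X'/(X'\cap t_wX)$ is torsion-free. Hence $w\omega_i$ attains its maximum on $\Pi_1$ at $[t_wX]$. By (T1), that maximum is $d_i(w)$.

Now $W_J$ fixes $u=u(C)$. So the convex function
$$f(y)=\max_{p\in\Pi_1}y(p-u),\qquad y\in(\mathbb R^J)^*,$$
is linear on each Weyl chamber and satisfies $f(w\omega_i)=x_C(wG_{J\setminus i})$. It is the support function of $\Pi_1-u$, which gives (a).

The cone $\{f<0\}$ is convex. Its image in the sphere retracts onto the subcomplex in (b), by shrinking the barycentric coordinates of the nonnegative vertices to zero. This gives (b).

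For (c), we have $\mathrm{Hom}(Y,X/X')=0$. So $\mathrm{Hom}^k(Y,X')$ injects into $\mathrm{Hom}^k(Y,X)=0$ for $k=0,1$. Apply (1). ∎

## 4. The classification

Call an allowed coset $C$ **critical** if:

- $h(C)>0$;
- $r_j(C)\le0$ for all $j$;
- $x_C(v)\ge0$ for every allowed vertex $v$.

The next proposition is the main step. At a critical coset we show, from the bottom up, that the lower cohomology objects are orthogonal to the top one.

**Proposition 9.** *If $E$ is admissible and $C$ is critical, then $E\in g\mathcal A[n]$ for some $g\in C$.*

*Proof.* Shift so that $n=0$. If an allowed vertex $v$ has $x_C(v)=0$, then $u(v)=u(C)$ and $v$ is again critical. Passing to smaller cosets, we may assume that $x_C>0$ at all allowed vertices. Let $J$ be the type of $C$, possibly empty.

For $m\le l\le0$, call an allowed $g\in C$ **$l$-good** if $H_k(g^{-1}E)$ is orthogonal to $X_g$ and to $\mathcal N_J$ for all $k<l$. Every allowed element is $m$-good. Given an $l$-good element with $l<0$, we will find an $(l+1)$-good one.

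Move the given element to $1$. Write $X=H_0E$ and $Y=H_lE$, and consider the truncation triangle
$$E'\to E\to E'',\qquad E'\in\mathcal D_{[l,0]},\quad E''\in\mathcal D_{<l}.$$

*Step 1: whenever $1$ is $l$-good, $\mathrm{Hom}^k(Y,X)=0$ for $k=0,1$.*

By (2), a nonzero class gives a nonzero composite
$$E'\to Y[l]\to X[l+k]\to E[l+k].$$
Since $E''$ is orthogonal to $X$, the map $E'\to X[l+k]$ extends to $E$. We obtain a nonzero map $\varphi:E\to X[l+k]\to E[l+k]$. This is impossible if $l+k<0$.

Otherwise $l=-1$ and $k=1$. Then $\varphi$ factors through $X\to E$ and vanishes on $H_0$. The endomorphisms with these two properties form a square-zero ideal of $\mathrm{End}(E)$. That ideal is zero by semisimplicity, a contradiction.

*Step 2: we may assume that all of $W_J$ is allowed and $\mathrm{Hom}(Y,\mathcal N_J)=0$.*

By Step 1, Lemma 6 applies to $E'$ and gives an apartment $bW_J$ containing $1$. The group $G_J$ fixes $E''$ and its cohomology objects, because they are orthogonal to $\mathcal N_J$. So every element of this apartment is allowed for $E$, and the cohomology objects below degree $l$ do not change.

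By (T1), $bX_b$ is an extension of an object of $\mathcal D_J$ by $X$. So those lower cohomology objects are orthogonal to $bX_b$, and hence to $X_b$. Thus $b$ is $l$-good.

Move $b$ to $1$ and redefine $X,Y,E'$ accordingly. Now $E'\in\Delta_J\mathcal D_{\ge l}$, so $\mathrm{Hom}(Y,\mathcal N_J)=0$ by (T2).

*Step 3: $1$ is now $(l+1)$-good.*

By Step 1 and Lemma 8(c), the function $([Y],\cdot)$ is nonnegative on $\Pi_1$. By Lemma 8(a), $u=u(C)$ is an interior point of $\Pi_1$. But
$$([Y],u)=\sum_j[Y]_j\,r_j(C)\le0.$$
So this function vanishes on all of $u+\mathbb R^J$. It follows that $([Y],\alpha_j)=0$ for $j\in J$, and that $\mathrm{Hom}(X',Y)=0$ whenever $X/X'\in\mathcal N_J$.

Taking $X'=X$ and using Step 1 and duality, we see that $Y$ is orthogonal to $X$.

Let $j\in J$. Since $\Pi_1$ has nonempty interior, $S_j$ is a composition factor of some quotient of $X$ lying in $\mathcal N_J$. Hence one of the subobjects $X'$ surjects onto $S_j$, and so $\mathrm{Hom}(S_j,Y)=0$. Also $\mathrm{Hom}(Y,S_j)=0$ and $([Y],\alpha_j)=0$. By (1), $Y$ is orthogonal to $S_j$. This completes Step 3.

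By induction there is a $0$-good element $g$. Then $g^{-1}E$ is the orthogonal direct sum of $X_g$ and its lower truncation. We have $X_g\ne0$ because $h(C)>0$. Admissibility forces $g^{-1}E=X_g$. ∎

**Proof of Theorem 2.** (1) Choose $m\le n$ with $\mathcal P[m,n]\neq\emptyset$ and $n-m$ minimal. Suppose $m<n$. Then $h>0$ on $\mathcal P[m,n]$, and $h$ attains its minimum at some $C=gG_J$.

By Lemma 7, an allowed vertex with $x_C<0$ would have smaller height. So would $gG_{J\cup j}$ if $r_j(C)>0$. Hence $C$ is critical, and Proposition 9 contradicts the minimality of $n-m$.

(2) By (1), write $E=gM[n]$ with $M\in\mathcal A$ and $\sum_i[M]_i$ minimal. Suppose $([M],\alpha_i)>0$ for some $i$.

If $\mathrm{Hom}(M,S_i)=0$, then $s_i^{-1}M\in\mathcal A$ by (T2). If $\mathrm{Hom}(S_i,M)=0$, then $s_iM\in\mathcal A$ by (T3). Either object has class $[M]-([M],\alpha_i)\alpha_i$, contradicting minimality.

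So there is a nonzero composite $M\to S_i\to M$. It is invertible, so $M\cong S_i$. The shift can be absorbed into $g$, since $s_iS_i=S_i[1]$. A spherical object has $([M],[M])=2>0$, so it falls under this case.

(3) Let $\mathcal B$ be such a heart. Its simple objects form a basis of $K_0(\mathcal D_0)=\mathbb Z^I$. Let $E$ be their direct sum. Then $\mathrm{Hom}^{<0}(E,E)=0$ and $\mathrm{End}(E)$ is semisimple.

An orthogonal decomposition of $E$ would give one of $\mathcal D_0$. Each $S_i$ would lie in one factor, contradicting the connectedness of $\Gamma$. So $E$ is admissible, and (1) gives $\mathcal B\subset g\mathcal A_0[n]$. Nested hearts are equal. ∎

## 5. Freeness

We first treat spherical subsets. Faithfulness in this case is due to Brav–Thomas [BT].

**Lemma 10.** *Let $J$ be spherical and $\mathcal N=\mathcal N_J$.*

*(a) Every heart $\mathcal B$ of $\mathcal D_J$ with $\mathcal N[k]\le\mathcal B\le\mathcal N$ equals $w_1\cdots w_k\mathcal N$ for some $w_i\in W_J$. In particular there are finitely many such hearts.*

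*(b) If $g\in G_J$ and $g\mathcal N=\mathcal N$, then $g=1$.*

*Proof.* (a) Let $k\ge1$. Let $\mathcal F_w$ consist of the $F\in\mathcal N$ with $\mathrm{Hom}(H_0Z,F)=0$ for all $Z\in\mathcal B$. By (2), it contains $H_kZ$ for all $Z\in\mathcal B$. So $\mathcal B\subset w\mathcal D_{[0,k-1]}$ by (T1) and (T2). Induct on $k$.

(b) Every element of $G_J$ has the form $\beta^{-1}\gamma$ with $\beta,\gamma$ positive words. We show that $\beta\mathcal N=\gamma\mathcal N=:\mathcal B$ implies $\beta=\gamma$, by induction on the number of hearts between $\mathcal B$ and $\mathcal N$.

Each letter strictly lowers the heart, so if one word is empty then both are. Otherwise write $\beta=s_i\beta'$ and $\gamma=s_j\gamma'$. If $i=j$, cancel and use induction.

If $i\ne j$, then (T4) gives $S_i,S_j\in\mathcal D^{\mathcal B}_{\le-1}$, and hence $\mathcal B\le\Delta_{\{i,j\}}\mathcal N$. By (a), $\mathcal B=\Delta_{\{i,j\}}\eta\,\mathcal N$ with $\eta$ positive. The element $\Delta_{\{i,j\}}$ has positive expressions beginning with either $s_i$ or $s_j$. Cancelling that letter and using induction gives $\beta=\Delta_{\{i,j\}}\eta=\gamma$. ∎

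For the rest of this section $\Gamma$ is not Dynkin. By [Kac, Theorem 4.3] and averaging, there is an $\mathrm{Aut}\,\Gamma$-invariant vector $a\in\mathbb Z_{>0}^I$ such that:

- $(a,\alpha_i)=0$ for all $i$, if $\Gamma$ is affine;
- $(a,\alpha_i)<0$ for all $i$, if $\Gamma$ is indefinite.

We apply Section 3 to the admissible object $E=\bigoplus_iS_i^{\oplus a_i}$, with $m<n$.

**Lemma 11.** *Every allowed coset $C$ of type $J$ contains an allowed $b$ with $\mathrm{Hom}(S_j,X_b)\ne0$ for all $j\in J$. For such a $b$, all of $bW_J$ is allowed, and $g\mathcal N_J\le b\mathcal N_J$ for every allowed $g\in C$.*

By Lemma 10(b), this element is unique. We call it the **top** of $C$.

*Proof.* An element $g$ is allowed exactly when $g\mathcal A_0[n]\le\mathcal A_0\le g\mathcal A_0[m]$. So for allowed $g,g'\in C$ we have
$$g\mathcal N_J[n-m]\le g'\mathcal N_J\le g\mathcal N_J[m-n].$$
By Lemma 10, $C$ has finitely many allowed elements. Choose one, $b$, with $b\mathcal N_J$ maximal. For $j\in J$ the element $bs_j^{-1}$ is not allowed, so (T3) gives $\mathrm{Hom}(S_j,X_b)\neq0$.

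Now take $b=1$ and $n=0$. Every nonzero object of $\mathcal N_J$ has a simple quotient, so it maps nontrivially to $X_1$. Since $\mathrm{Hom}(H_mE,X_1)=0$, we get $\mathrm{Hom}(H_mE,\mathcal N_J)=0$. By (T1) and (T2), all of $W_J$ is allowed.

Finally, let $g\in C$ be allowed and $0\ne Z\in g\mathcal N_J$. Let $k$ be least with $H_kZ\neq0$. Then $\mathrm{Hom}(Z[-k],E)\ne0$ by (2). As $E\in g\mathcal D_{\le0}$, this forces $k\ge0$. So $g\mathcal N_J\le\mathcal N_J$. ∎

We now use Morse theory on posets, as in [BB]. Add cosets in increasing lexicographic order of $(h,-|J|)$. Comparable cosets are never tied. Adding a coset cones off its *descending link*, which is the join of the earlier cosets below it and the earlier cosets above it. A contractible link leaves the homotopy type unchanged, and an empty link creates a new component.

The lower part of the descending link of $C$ is
$$L(C)=\{C'\subsetneq C\text{ allowed}:h(C')<h(C)\}.$$
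By Lemma 7(a), it is empty exactly when $x_C\ge0$ at all allowed vertices.

**Lemma 12.** *Let $b$ be the top of $C=bG_J$. If $bW_J$ has a vertex with $x_C<0$, then $L(C)$ is contractible. Otherwise $L(C)$ is empty.*

*Proof.* Induct on $|J|$, and build $L(C)$ in the order just described. Let $C'\in L(C)$ have type $J'$. The lower part of its descending link is $L(C')$, which is contractible or empty by induction.

The upper part consists of the types $J'\subsetneq J''\subset J$ whose cosets have height at most $h(C')$. Put $J^+=\{j\in J:r_j(C')\ge0\}$. If $J^+=J'$, the upper part is empty by Lemma 7(a). Otherwise the same lemma shows that it is contracted by
$$J''\supset J''\cap J^+\subset J^+.$$

So every component of $L(C)$ is contractible and contains a coset $C'$ with
$$L(C')=\emptyset,\qquad r_j(C')<0\quad(j\in J\setminus J').$$

We claim that the top $c$ of such a $C'$ lies in $bW_J$. Take $c=1$ and $n=0$. By Lemma 11, $\mathcal N_J\le b\mathcal N_J$. So $F=\bigoplus_{j\in J}bS_j$ lies in $\mathcal D_{\le0}$. Let $Y=H_{-k}F\in\mathcal N_J$ be its lowest nonzero cohomology object.

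Suppose $k\ge2$. Since $E\in b\mathcal D_{\le0}$, we have $\mathrm{Hom}^{\le1}(F[k],E)=0$. By (2), $\mathrm{Hom}(Y,X_1)=\mathrm{Hom}^1(Y,X_1)=0$. As $1$ is the top of $C'$, this implies $\mathrm{Hom}(Y,\mathcal N_{J'})=0$.

The apartment $W_{J'}$ is allowed and $L(C')=\emptyset$. So parts (a) and (c) of Lemma 8 give $([Y],u(C'))\ge0$. On the other hand, $[Y]$ is supported on $J$ but not on $J'$, so
$$([Y],u(C'))=\sum_{j\in J\setminus J'}[Y]_j\,r_j(C')<0.$$
This contradiction shows $k\le1$, that is, $b\mathcal N_J[1]\le\mathcal N_J\le b\mathcal N_J$. Lemma 10 now proves the claim.

By the claim and Lemma 7(a), every component of $L(C)$ contains a vertex of $bW_J$ with $x_C<0$. All such vertices belong to $L(C)$, by Lemma 11. Two adjacent ones are joined through a coset $bwG_{J\setminus\{i,j\}}\in L(C)$. By Lemma 8(b), there is at most one component. ∎

**Proposition 13.** *The poset $\mathcal P$ is contractible, and $g\mathcal A_0[k]=\mathcal A_0$ implies $g=1$ and $k=0$.*

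*Proof.* Put
$$\Sigma_k=\{g:E\in g\mathcal A[k]\}=\{g:g\mathcal A_0[k]=\mathcal A_0\}.$$
Let $\mathrm{St}(g)\subset\mathcal P$ be the cone of cosets containing $g$. For distinct $g,g'\in\Sigma_k$ these cones are disjoint. Indeed, if $gG_J=g'G_J$, then $g\mathcal N_J=g\mathcal D_J\cap\mathcal A_0[-k]=g'\mathcal N_J$, and Lemma 10(b) applies.

We show by induction on $n$ that the inclusion of the discrete set $\Sigma_m\sqcup\dots\sqcup\Sigma_n$ into $\mathcal P[m,n]$ is a homotopy equivalence. For $n=m$, the poset is the disjoint union of the cones $\mathrm{St}(g)$ with $g\in\Sigma_m$. Now let $n>m$.

*The critical cosets.* By Proposition 9, each has the form $C=gG_J$ with $g\in\Sigma_n$. Such a $g$ permutes the $S_i$ up to shift by a graph automorphism, so $d(g)=a$. Also $g$ is the top of $C$.

- If $\Gamma$ is indefinite, then $(a-u(C),\alpha_j)<0$ for $j\in J$. So $x_C(gG_{J\setminus j})<0$ for $j\in J$. The critical cosets are therefore exactly the singletons in $\Sigma_n$. By Lemma 7(a), any coset properly containing one has greater height.
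- If $\Gamma$ is affine, then $u(C)=a\in\Pi_g$ for every $C\in\mathrm{St}(g)$. So the support function in the proof of Lemma 8 is nonnegative, and $L(C)=\emptyset$ by Lemma 12. The critical cosets therefore form exactly the cones $\mathrm{St}(g)$ with $g\in\Sigma_n$.

In both cases, a noncritical coset comparable with a critical one comes later than it. So we can add all critical cosets to $\mathcal P[m,n-1]$ first, without changing the descending links of the other cosets. This adds one contractible component for each $g\in\Sigma_n$.

*The remaining cosets.* Let $C$ be noncritical of type $J$, with $h(C)>0$. If $L(C)\ne\emptyset$, then its descending link is contractible by Lemma 12. Otherwise $r_j(C)>0$ for some $j$. Put $K=\{k\in I:r_k(C)\ge0\}$. By Lemma 7, the upper part of the link is contracted by
$$J''\ \supset\ J''\cap K\ \subset\ (J''\cap K)\cup\{j\}\ \supset\ J\cup\{j\}.$$
This completes the induction.

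Taking the union over $m$ and $n$, the inclusion $\bigsqcup_k\Sigma_k\to\mathcal P$ is a homotopy equivalence. But $\mathcal P$ is connected, because the $s_i$ generate $G$. So $\bigsqcup_k\Sigma_k$ is the single point $1\in\Sigma_0$. ∎

The realization of $\mathcal P$ is the modified Deligne complex. By [CD], it is homotopy equivalent to the universal cover of the complexified hyperplane complement of $W$. That complement is therefore aspherical.

**Proof of Theorem 3.** Simple transitivity follows from Theorem 2(3) and Proposition 13.

For an autoequivalence $\Phi$, there is thus a unique pair $(n,g)$ such that $\Psi=g^{-1}\Phi[-n]$ preserves $\mathcal A_0$. Then $\Psi$ permutes the $S_i$ by a graph automorphism $\pi$, and $\Psi T_{S_i}(Z)\cong T_{S_{\pi(i)}}\Psi(Z)$ for all $Z$. Hence
$$\Phi(g'\mathcal A_0[n'])=g\,\pi(g')\,\mathcal A_0[n+n'].$$
The group $\mathbb Z\times(G\rtimes\mathrm{Aut}\,\Gamma)$ acts faithfully on $\mathbb Z\times G$ by this formula. So $\Phi\mapsto(n,g,\pi)$ is a homomorphism, with the stated kernel. ∎

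## 6. Applications

**Proof of Theorem 1.** We use three known facts.

- The cocores $L_i$ generate the wrapped Fukaya category [CDGG], and their endomorphism algebra is $\mathscr B_\Gamma$ [BEE, EkL]. So $L\mapsto\bigoplus_iCW^*(L_i,L)$ embeds the compact Fukaya category fully faithfully in the derived category $\mathcal D$ of $\mathscr B_\Gamma$-modules with finite-dimensional cohomology.
- The wrapped category is smooth and 2-Calabi–Yau [Ga, CDGG]. So $\mathcal D$ has Serre duality in dimension 2 [Ke, Lemma 4.1].
- The algebra $\mathscr B_\Gamma$ is semifree on the doubled quiver of $\Gamma$ in cohomological degree $0$, together with one loop of degree $-1$ at each vertex [EL, §3.2].

By the last fact, $\mathcal D$ has a bounded t-structure whose heart consists of the finite-dimensional $H^0\mathscr B_\Gamma$-modules. For two such modules, the standard resolution computes $\mathrm{Hom}^*(M,N)$ by a complex in degrees $0,1,2$:
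$$\bigoplus_i\mathrm{Hom}(M_i,N_i)\to\bigoplus_{i\to j}\mathrm{Hom}(M_i,N_j)\to\bigoplus_i\mathrm{Hom}(M_i,N_i).$$
So $\chi$ is the Cartan form on dimension vectors, and $\mathcal D$ is a $\Gamma$-category.

The suitably graded core spheres give the one-dimensional modules $S_i$. The class of the module of $L$ records its intersection numbers with the cocores, so it is the homology class of $L$. The Dehn twist $\tau_i$ acts on objects as $T_{S_i}$ [Se, Corollary 17.17].

Since $HF^*(L,L)\cong H^*(L;\Bbbk)$, Theorem 2(2) applies to $L$. This gives the concentration statement in (1), and all of (2). If $L\cong gS_i$, then $[L]$ is a real root. Otherwise $L\cong gM[n]$, where $M$ is an indecomposable quiver representation with $([M],\alpha_i)\le0$ for all $i$. Its support is connected, so $[M]$ is an imaginary root [Kac, Theorem 5.4]. Hence so is $[L]$.

For (3), give each compactly supported symplectomorphism the grading that is trivial at infinity. Then $\pi_0\mathrm{Symp}_c(X_\Gamma)$ acts on the derived compact Fukaya category [Se]. It sends core spheres to Lagrangian spheres, so it preserves $\mathcal D_0$ by (2). Apply Theorem 3 and project away from $\mathbb Z$. The preimage of $G$ has finite index and retracts onto $\langle\tau_i\rangle\cong G$. ∎

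**Proof of Corollary 4.** (1) The stability conditions with a given heart $g\mathcal A_0[n]$ form a connected set. Simple tilts and shifts stay in the same component [Br]. Now apply Theorem 2(3), noting that autoequivalences preserve finite length.

(2) Let $\delta$ be the null root. Every component contains a stability condition with $Z(\delta)\ne0$. By Theorem 2(2), each stable class is a real root or a multiple of $\delta$. There are finitely many real roots modulo $\mathbb Z\delta$. So the phases of stable objects can accumulate only at the phases of $\pm Z(\delta)$.

After a rotation, there are therefore no semistable objects with phase near an integer. By the support property, $\mathrm{Im}\,Z$ is then bounded below by a positive constant on the nonzero objects of the heart. So the heart has finite length, and (1) gives connectedness.

For the standard category, $\mathrm{Stab}^\circ$ covers a space homotopy equivalent to $S^1\times(\Omega/W)$, where $\Omega$ is the complexified hyperplane complement. The fundamental group $\mathbb Z\times G$ acts through even shifts and spherical twists [Br; HL, Theorem 1.1]. By Proposition 13 this action is faithful and the base is aspherical. So $\mathrm{Stab}^\circ$ is its contractible universal cover. ∎

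## References

- [AS] M. Abouzaid, I. Smith, *Exact Lagrangians in plumbings*, GAFA 22 (2012).
- [BB] M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
- [BDL] A. Bapat, A. Deopurkar, A. Licata, *Spherical objects and stability conditions on 2-CY quiver categories*, Math. Z. 303 (2023).
- [BEE] F. Bourgeois, T. Ekholm, Y. Eliashberg, *Effect of Legendrian surgery*, Geom. Topol. 16 (2012).
- [Br] T. Bridgeland, *Stability conditions and Kleinian singularities*, IMRN (2009).
- [BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).
- [CD] R. Charney, M. Davis, *The K(π,1)-problem for hyperplane complements associated to infinite reflection groups*, JAMS 8 (1995).
- [CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, Ann. Sci. ÉNS 57 (2024).
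- [EkL] T. Ekholm, Y. Lekili, *Duality between Lagrangian and Legendrian invariants*, Geom. Topol. 27 (2023).
- [EL] T. Etgü, Y. Lekili, *Koszul duality patterns in Floer theory*, arXiv:1502.07922.
- [Ga] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.
- [HL] E. Heng, A. Licata, *Stability conditions and Artin–Tits groups*, arXiv:2412.15919.
- [HW] W. Hara, M. Wemyss, *Spherical and semibrick classifications*, arXiv:2205.11552.
- [Ik] A. Ikeda, *Stability conditions for preprojective algebras and root systems of Kac–Moody Lie algebras*, arXiv:1402.1392.
- [IU] A. Ishii, H. Uehara, *Autoequivalences of derived categories on the minimal resolutions of Aₙ-singularities on surfaces*, J. Differential Geom. 71 (2005).
- [IUU] A. Ishii, K. Ueda, H. Uehara, *Stability conditions on Aₙ-singularities*, J. Differential Geom. 84 (2010).
- [Kac] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.
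- [Ke] B. Keller, *Calabi–Yau triangulated categories*, in *Trends in Representation Theory of Algebras and Related Topics*, EMS, 2008.
- [KSW] A. Keating, I. Smith, M. Wemyss, *Splitting symplectic monodromy*, arXiv:2601.20438.
- [Mi] Y. Mizuno, *Classifying τ-tilting modules over preprojective algebras of Dynkin type*, Math. Z. 277 (2014).
- [OA] OpenAI, *Harmonic heights and the Artin K(π,1) conjecture*, manuscript, 2026 (cited from memory, unverified).
- [PS] G. Paolini, M. Salvetti, *Proof of the K(π,1) conjecture for affine Artin groups*, Invent. Math. 224 (2021).
- [Se] P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, EMS, 2008.
- [ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).
- [Wu] W. Wu, *Exact Lagrangians in Aₙ-surface singularities*, Math. Ann. 359 (2014).
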